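# Isogenies, CM lifts and Tate's theorem modulo $p$ for exceptional Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every adjoint Shimura datum and all but finitely many primes $p$, we construct the groupoid of $p$-isogenies on the special fibre of the integral canonical model. We prove Rapoport–Zink uniformization of every isogeny class, Tate's theorem on automorphism groups, and the existence of a CM lift in every isogeny class. The basic locus is a single isogeny class. No abelian varieties are used, so the results apply to types $E_6$, $E_7$ and all forms of type $D$. They extend the Xiao–Zhu construction of cycles to these varieties.

## 1. Introduction

Let $(G,\mathcal D)$ be a Shimura datum with $G$ adjoint and reflex field $E$. Fix a neat level $K$. Let $p$ be a large prime, so that $K=K_pK^p$ with $K_p$ hyperspecial. Let $\mathfrak p\mid p$ be a place of $E$, with residue field $\mathbb F_{p^r}$.

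Put $k=\overline{\mathbb F}_p$, $W=W(k)$, $L=W[1/p]$ and $\breve K=G(W)$, and let $\sigma$ be the Frobenius. Let $C$ be a completed algebraic closure of $L$, and fix an isomorphism $C\simeq\mathbb C$ over $E$. At infinite level,
$$\mathrm{Sh}(C)=G(\mathbb Q)\backslash \mathcal D\times G(\mathbb A_f).$$

Let $S=S_{K^p}$ be the perfection of the geometric special fibre of the integral canonical model, and let $S_\infty=\varprojlim_{K^p}S_{K^p}$. It carries a $G$-shtuka $P$ of minuscule type $\mu$. We normalize $\mu$ so that $P_x\simeq(G_W,b\sigma)$ with $b\in\breve K\mu(p)\breve K$. Put
$$X=X_\mu(b)=\{g\breve K: g^{-1}b\sigma(g)\in\breve K\mu(p)\breve K\},\qquad J=J_b(\mathbb Q_p).$$
Let $s:H\to S$ classify a point $x$ with a quasi-isogeny from $P_x$ to another shtuka $P'$ of type $\mu$. Its fibres are the varieties $X_\mu(b)$.

*Isogeny* is the equivalence relation on $S_\infty(k)$ generated by pairs of reductions of points in one $G(\mathbb A_f)$-orbit of $\mathrm{Sh}(C)$.

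**Theorem 1.1.** *For all but finitely many $p$, the following hold.*

1. *(Isogenies.) There is a Hecke-equivariant morphism $t:H\to S$, defined over $\mathbb F_{p^r}$, with $t^*P\simeq P'$. It makes $H$ a groupoid over $S$, through which the reductions of the $p$-Hecke correspondences factor.*
2. *(Uniformization.) For each $x\in S_\infty(k)$ there are a connected reductive $\mathbb Q$-group $I_x$ with $I_x(\mathbb R)$ compact, an embedding $I_x(\mathbb A_f)\subset J\times G(\mathbb A_f^p)$, and a $G(\mathbb A_f^p)$-equivariant bijection*
$$I_x(\mathbb Q)\backslash X(k)\times G(\mathbb A_f^p)\xrightarrow{\ \sim\ }\{\text{points isogenous to }x\}.$$
*Frobenius acts on the left side by $(b\sigma)^r$.*
3. *(Tate's theorem.) Sufficiently divisible powers of the crystalline and $\ell$-adic Frobenius elements of $x$ are the components of one semisimple element of $I_x(\mathbb Q)$. Their centralizers in $J_b$ and $G_{\mathbb Q_\ell}$ are $I_{x,\mathbb Q_p}$ and $I_{x,\mathbb Q_\ell}$.*
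4. *(CM lifts.) For each maximal torus $T\subset I_x$, the isogeny class of $x$ contains the reduction of a special point attached to an embedding $T\hookrightarrow G$.*
5. *(Basic locus.) The basic locus is one isogeny class. Its group $I$ is an inner form of $G$, and there is an isomorphism of perfect schemes*
$$I(\mathbb Q)\backslash X\times G(\mathbb A_f^p)/K^p\simeq S^{\rm basic}.$$

Part (1) gives the diagram of [XZ, Hypothesis 7.3.2] for a Shimura variety paired with itself.

**Corollary 1.2.** *Let $d=\dim S$, and suppose the space $V^{\mathrm{Tate}_p}$ of [XZ] is nonzero. Then $S^{\rm basic}$ has pure dimension $d/2$, and*
$$H_d^{\rm BM}(S^{\rm basic})\simeq C\big(I(\mathbb Q)\backslash I(\mathbb A_f)/K,\overline{\mathbb Q}_\ell\big)\otimes V^{\mathrm{Tate}_p}.$$
*The cycle class map is injective on each isotypic component whose Satake parameter is general in the sense of [XZ, Definition 1.4.2].*

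This includes type ${}^2E_6$, the one entry in the tables of [XZ, Remark 4.2.11] that does not occur in abelian type.

**Previous results.** For Hodge and abelian type, this theory is due to Kisin [Ki], following Tate, Honda, Kottwitz and Rapoport–Zink. See also [XZ, §7], [PR] and [ShW].

For exceptional data, Bakker–Shankar–Tsimerman [BST] and Madapusi–Youcis [MY] constructed canonical models at large primes. They obtain CM lifts on the $\mu$-ordinary locus. The paper [BST] also proves $\ell$-adic semisimplicity at all points, crystalline semisimplicity at $\mu$-ordinary points, and a form of Tate's theorem at ordinary points. Compatibility of the Frobenius classes is proved in [KP] and [HKKP]. Crystalline semisimplicity at general points is still an assumption in [Bh].

Madapusi and Youcis announce forthcoming work of Lee and Madapusi on uniformization, CM lifts, Igusa stacks and point counting for their models. I know of no available text of that work and do not use it. To my knowledge, the proof below is the first available proof of Theorem 1.1 for exceptional data.

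We treat only adjoint groups, and the excluded primes are not explicit. We do not prove the Langlands–Rapoport parametrization of the set of isogeny classes, or surjectivity of the cycle class map.

**Method.** We define isogenies by reducing chains of Hecke correspondences from characteristic zero. Two facts must be proved.

- Chains reach every point of $X$. This follows from an explicit lifting lemma (§4).
- Closed chains act trivially. A counterexample could be moved to a point with finite prime-to-$p$ Hecke orbit (§7). At such a point, the stabilizer is an arithmetic group that determines the point (§6).

## 2. Inputs

For almost all $p$, statements (S1)–(S5) hold by [MY]. Their models satisfy the axioms of [PR, Conjecture 4.2.2].

**(S1)** The smooth models $\mathscr S_{K^p}$ over $\mathcal O_{E,\mathfrak p}$ form a finite étale tower with a $G(\mathbb A_f^p)$-action, and neat $K^p$ act freely. The tower carries an equivariant shtuka $P$ extending the one attached to the $K_p$-torsor on the generic fibre.

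**(S2)** Over the completion $\widehat{\mathscr S}_x$ at $x\in S(k)$, the shtuka $P$ has a framing by the isocrystal of $P_x$ that is the identity at $x$. This framing identifies $\widehat{\mathscr S}_x^{\diamondsuit}$ with the completion of the integral local Shimura variety at its base point. Here a *framing* is an isomorphism of the associated $G$-bundle on the Fargues–Fontaine curve with a constant bundle $\mathcal E_b$.

**(S3)** A point over a finite extension of $L$ extends to $\mathscr S$ if and only if its $p$-adic representation is potentially crystalline.

**(S4)** Every shtuka of type $\mu$ over $k$ occurs as some $P_x$.

**(S5)** The special fibre maps equivariantly to the stack of $G$-zips. The Kodaira–Spencer map is an isomorphism, by the formal étaleness in [MY] and the deformation theory of [GM]. Hence the canonical bundle $\omega$ is equivariantly pulled back from that stack.

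Fix a prime $\ell_0$, and shrink the original $K$ so that it has a pro-$\ell_0$ direct factor $K_{\ell_0}$. Choose finitely many double cosets, closed under inversion, that generate $G(\mathbb Q_{\ell_0})$. Spreading out gives the following for almost all $p$.

**(S6)** The Baily–Borel compactification extends projectively, with an ample line bundle extending a power of $\omega$. The chosen Hecke correspondences extend to finite correspondences compatible with this bundle. A toroidal compactification extends to a smooth proper scheme with relative normal crossings boundary.

Let $\mathcal M$ be the local Shimura variety of $(G,b,\mu)$ at infinite level [SW]. The group $J$ acts freely on the left of $\mathcal M(C)$, and $G(\mathbb Q_p)$ acts on the right. The de Rham period map $\mathcal M\to\mathcal F^a$ is a $G(\mathbb Q_p)$-torsor. The open subspace $\mathcal F^a$ of the flag variety contains all weakly admissible classical points, and it is geometrically connected [GL].

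There is a continuous specialization map $\mathrm{sp}:|\mathcal M/K_p|\to|X|$; see [Gl]. We write $y\in X$ for a $k$-point, $P_y$ for its shtuka, and $J_y$ for its stabilizer, a compact open subgroup of $J$.

## 3. Transport along Hecke correspondences

**Lemma 3.1** (compare [PR, §4.2]). *Let $R$ be a normal, flat, complete noetherian local $W$-algebra with residue field $k$. An automorphism of $\mathcal E_b$ over $\operatorname{Spd}R$ that is trivial at the closed point is trivial.*

*Proof.* We have $\operatorname{Aut}(\mathcal E_b)=\tilde J^{>0}\rtimes J$ with $\tilde J^{>0}$ separated [FS, III.5]. The component in $J$ is constant. Over a finite extension of $L$, every automorphism lies in $J$, because the Galois invariants of the period ring are $L$.

So the automorphism is trivial at all classical points of the generic fibre. These are dense in $\operatorname{Spd}R$ by flatness [AGLR, §2]. ∎

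In particular, the framings in (S2) are unique.

Let $Z$ be a scheme of finite type over $W$, or the perfection of one over $k$, with maps $s,t:Z\to\mathscr S$. Call a quasi-isogeny $\phi:s^*P\dashrightarrow t^*P$ *horizontal* if, on the completion at each $z\in Z(k)$, it is the constant $\phi_z$ in these framings. This property is preserved by pullback and composition.

**Lemma 3.2.** *Suppose $Z$ is perfect and $\phi$ is a horizontal isomorphism. The locus where $s=t$ and $\phi=1$ is open and closed.*

*Proof.* It is closed. On the completion at one of its points, $\phi$ is an isomorphism of framed shtukas. By (S2), $s=t$ there. Also $\phi=1$ there, since framed shtukas have no automorphisms. Both equalities then hold on a Zariski neighbourhood. ∎

For $g\in G(\mathbb Q_p)$, let $\mathscr T_g$ be the normalization of $\mathscr S\times\mathscr S$ in the Hecke correspondence $\mathrm{Sh}_{K\cap gKg^{-1}}$. It is normal and flat, and it is finite over $\mathscr S\times\mathscr S$. Its formation commutes with étale change of $K^p$.

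**Lemma 3.3.** *The projections $s,t:\mathscr T_g\to\mathscr S$ are proper. The quasi-isogeny on the generic fibre extends to a horizontal quasi-isogeny on $\mathscr T_g$.*

*Proof.* Choose a compactification of $s$ in which $\mathscr T_g$ is dense. Its boundary lies in the special fibre. By flatness, a closed boundary point is the specialization of a classical point whose source is integral. The target is then integral by (S3). Finiteness over $\mathscr S\times\mathscr S$ puts the specialization in $\mathscr T_g$. So the boundary is empty. The same argument applies to $t$.

Homomorphisms of shtukas extend uniquely from the generic fibre of a normal flat scheme. On the perfect special fibre they give homomorphisms of Witt vector shtukas [PR, Theorems 2.7.7 and 2.3.8]. Apply this in each representation, after multiplying by a power of $p$. Horizontality follows from Lemma 3.1. ∎

Let $\mathrm{Fr}$ be the $p^r$-Frobenius of $S$. The Frobenius quasi-isogeny between $P$ and $\mathrm{Fr}^*P$ is also horizontal. Indeed, by uniqueness, the framing at $\mathrm{Fr}(x)$ pulls back to the Frobenius twist of the framing at $x$, and framings commute with Frobenius.

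Fix $b$. Let $\mathcal I$ be the set of pairs $a=(x,\iota)$, where $x\in S_\infty(k)$ and $\iota:P_x[1/p]\simeq(G_L,b\sigma)$. It has commuting actions of $J$ on the left and $G(\mathbb A_f^p)$ on the right. The lattice $\iota(P_x)$ is a point of $X$. Write $\mathcal I_y$ for the fibre over $y\in X$, which is nonempty by (S4).

For $a=(x,\iota)\in\mathcal I_y$, statement (S2) gives a bijection $m\mapsto\langle a,m\rangle$ from $\mathrm{sp}^{-1}(y)\subset\mathcal M(C)$ to the points of $\mathrm{Sh}(C)$ reducing to $x$. It satisfies
$$\langle jag,jm\kappa\rangle=\langle a,m\rangle g\kappa\qquad(j\in J,\ g\in G(\mathbb A_f^p),\ \kappa\in K_p).\tag{3.1}$$
For fixed $m$, the map $a\mapsto\langle a,m\rangle$ is injective, since $J$ acts freely on $\mathcal M(C)$. The Hodge–Tate period of $\langle a,m\rangle$ is that of $m$.

We use two kinds of steps between points of $X$.

- A *Hecke step* is a pair $(m,g)\in\mathcal M(C)\times G(\mathbb Q_p)$. It goes from $\mathrm{sp}(m)$ to $\mathrm{sp}(mg)$. The point $\langle a,m\rangle$ specializes to a point $z$ of $\mathscr T_g$, and we put $\tau_{m,g}(a)=(t(z),\iota\phi_z^{-1})$. Horizontality gives
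$$\langle\tau_{m,g}(a),mg\rangle=\langle a,m\rangle g.\tag{3.2}$$
- A *Frobenius step* goes from $y$ to $(b\sigma)^ry$. Its transport is $\Phi(x,\iota)=(\mathrm{Fr}\,x,\iota\varphi^r)$, where $\varphi$ is the Frobenius of $P_x$.

A *chain* $c$ from $y$ to $y'$ is a finite sequence of steps. It defines $\tau_c:\mathcal I_y\to\mathcal I_{y'}$. This map commutes with $G(\mathbb A_f^p)$, and $j\tau_c=\tau_{jc}j$. The *type* of $c$ records the sequence of double cosets $K_pgK_p$ and Frobenius steps.

Each type has a *chain space* $Z$. It is the fibre product over $S$ of the corresponding perfect special fibres of the $\mathscr T_g$ and graphs of Frobenius. It has proper maps $s,t$ to $S$ and a horizontal quasi-isogeny $\phi$. Every $k$-point of $\mathscr T_g$ lifts to characteristic zero, so for $a=(x,\iota)$,
$$\{\tau_c(a):c\text{ of this type}\}=\{(t(z),\iota\phi_z^{-1}):z\in Z_\infty(k),\ s(z)=x\}.\tag{3.3}$$

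**Lemma 3.4.** *For each chain $c$, some compact open subgroup $U_c\subset J$ fixes its endpoints and commutes with $\tau_c$.*

*Proof.* The map $\Phi$ commutes with $J$, so consider a Hecke step $(m,g)$ from $y$ to $y'$. Choose a closed ball $D$ around $m$ in $\mathcal M_C/(K_p\cap gK_pg^{-1})$ on which the two specializations are constantly $y$ and $y'$.

Fix $a=(x,\iota)$ and a level $K^p$. Consider the closed set of $z\in\mathscr T_g(k)$ over $x$ for which $\iota\phi_z^{-1}(P_{t(z)})=y'$. On it, $t^*P$ is horizontally isomorphic to a constant shtuka. By Lemma 3.2, $t$ is constant on each connected component. The set is therefore finite.

All points of $D(C)$ specialize into this finite set. Since $D$ is a connected affinoid, they specialize to a single point. Hence $\tau_{m',g}(a)$ is independent of $m'\in D(C)$, for every $a$. Choose $U_c\subset J_y\cap J_{y'}$ with $U_cm\subset D$. ∎

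## 4. Chains reach every point

**Lemma 4.1.** *If $y,y'\in X$ have $\sigma$-invariant relative position $\lambda$, they are joined by a Hecke step of type $K_p\lambda(p)K_p$.*

*Proof.* Write the two shtukas as $(G_W,B\sigma)$ and $(G_W,B'\sigma)$. The quasi-isogeny is an element $h$ satisfying
$$Bh'=hB',\qquad h'=\sigma(h).$$
Both $h$ and $h'$ lie in $\breve Kp^\lambda\breve K$. In $A=A_{\rm inf}(\mathcal O_C)$, put $u=[(p^\flat)^{1/2}]$ and $\xi=p-u^2$.

We will lift $B,B'$ along $A\to W$ to elements $\tilde B,\tilde B'\in G(A)\mu(\xi)G(A)$ with $\tilde Bh'=h\tilde B'$. This gives two Breuil–Kisin–Fargues modules and a quasi-isogeny between them. The framing of the first special fibre extends to a framing of the first module [SW, Lectures 13–14]. Transport it to the second module by $h$. The resulting points of $\mathcal M/K_p$ have the same period and specialize to $y,y'$. Their étale lattices have relative position $\lambda$, as required.

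To construct the lifts, forget the relation $h'=\sigma(h)$. The problem is then invariant under independent changes of basis by $\breve K$ at the four corners of the square $Bh'=hB'$.

*Normal form.* Arrange that $Bh'=p^\nu$ with $\nu$ dominant, and let $G_\nu$ be the centralizer of $\nu$. Since $\mu$ is minuscule, $B\breve K$ and $\breve KB'$ are points of two flag varieties over $k$.

The pairs $(k_0,k_1)\in\breve K^2$ with $k_0p^\nu=p^\nu k_1$ act on these two points. They act through two opposite parabolics with common Levi factor $G_\nu$, and the two unipotent radicals act independently. By the Bruhat decomposition, we can move each point into the $G_\nu$-orbit of a torus-fixed point. The two stabilizers in $G_\nu$ are then parabolic, so they share a maximal torus. We may therefore assume
$$B=p^{\mu_1},\quad B'=p^{\mu_2},\quad h'=p^{\nu-\mu_1},\quad h=p^{\nu-\mu_2},$$
with $\mu_1,\mu_2$ Weyl conjugates of $\mu$.

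Let $\mu_i^-$ be the $G_\nu$-antidominant conjugate of $\mu_i$. Then $\nu-\mu_i^-$ is dominant, because $\mu$ is minuscule. So it equals $\lambda$ for both $i$. Thus $\mu_1$ and $\mu_2$ are conjugate in $G_\nu$. It suffices to find lifts in $G_\nu$ satisfying
$$p^{\mu_2}\tilde B=\tilde B'p^{\mu_1}.\tag{4.1}$$

*Reduction to $\mathrm{GL}_2$.* We claim that $\mu_2=\mu_1-\sum_{i=1}^n\beta_i^\vee$ for orthogonal roots $\beta_i$ of $G_\nu$ with $\langle\beta_i,\mu_1\rangle=1$ and $\langle\beta_i,\mu_2\rangle=-1$.

Suppose some such roots have been chosen and $\mu'=\mu_1-\sum\beta_i^\vee\ne\mu_2$. Distinct Weyl conjugates lie in no common closed chamber. So some root $\beta$ of $G_\nu$ has $\langle\beta,\mu'\rangle=1$ and $\langle\beta,\mu_2\rangle=-1$. Since $\mu_2+\beta_i^\vee$ is minuscule, $\langle\beta,\beta_i^\vee\rangle\ge0$. On the other hand,
$$1\ge\langle\beta,\mu_1\rangle=1+\sum\langle\beta,\beta_i^\vee\rangle.$$
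So $\beta$ is orthogonal to all the $\beta_i$ and can be added to the list. The claim follows.

No $\beta_i+\beta_j$ is a root, since it pairs to $2$ with $\mu_1$. By reflection, no $\beta_i-\beta_j$ is a root. The corresponding copies of $\mathrm{SL}_2$ therefore commute. We obtain a homomorphism
$$\mathrm{GL}_2\times_{\det}\cdots\times_{\det}\mathrm{GL}_2=\mathrm{SL}_2^n\rtimes\mathbb G_m\to G_\nu.$$
Its restriction to the diagonal $\mathrm{GL}_2$ sends $\operatorname{diag}(z,1)$ to $\mu_1(z)$ and $\operatorname{diag}(1,z)$ to $\mu_2(z)$. (For $n=0$, use $\mu_1\circ\det$.) Let $\tilde B,\tilde B'$ be the images of
$$\begin{pmatrix}p&u\\u&1\end{pmatrix}=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}\xi&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad
\begin{pmatrix}1&u\\u&p\end{pmatrix}=\begin{pmatrix}1&0\\u&1\end{pmatrix}\begin{pmatrix}1&0\\0&\xi\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix}.$$
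They lift $B,B'$. Both sides of (4.1) are the image of $\left(\begin{smallmatrix}p&u\\pu&p\end{smallmatrix}\right)$. ∎

**Proposition 4.2.** *Any two points of $X$ are joined by a chain of Hecke steps. For points in a bounded subset, finitely many types suffice.*

*Proof.* We first join every point of a bounded set to a fixed finite set, using finitely many types.

Choose $b$ superbasic in a standard Levi subgroup $M$, with standard parabolic $MN$. Write $y=nl\breve K$ with $n\in N(L)$ and $l\in M(L)$ bounded. Then $l\breve K\in X$, since contraction by a cocharacter preserves the closed Schubert variety of $\mu$.

Choose a $\sigma$-invariant central cocharacter $\chi$ of $M$ that is strictly positive on $N$. Then $\chi(p)\in J$. For large $e$, uniformly in $y$, the point $\chi(p)^{-e}l\breve K\in X$ has relative position $e\chi$ to $y$. By Lemma 4.1, we are reduced to a bounded set of points in the affine Grassmannian of $M$.

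The group $M_{\rm ad}$ is a product of unramified restrictions of scalars of groups $\mathrm{PGL}_n$ [CKV, Lemma 3.1.1]. Consider one factor, of degree $f$. Its isocrystal can be written as $\bigoplus_{i\in\mathbb Z/f}V_i$, with spanning vectors $e_{i,j}\in V_i$ satisfying
$$e_{i,j+n}=pe_{i,j},\qquad Fe_{i,j}=e_{i+1,j+c_i}.$$
Our point gives lattices $\Lambda_i$ with $p^{d_i+1}\Lambda_{i+1}\subset F\Lambda_i\subset p^{d_i}\Lambda_{i+1}$, for some integers $d_i$.

Put $\operatorname{val}(\sum_j[a_j]e_{i,j})=\min\{j:a_j\neq0\}$, and define
$$\Lambda^+=\{w\in\Lambda:\operatorname{val}(w)>\min\operatorname{val}(\Lambda)\}.$$
This sublattice has colength one. The operation preserves inclusions and commutes with $F$ and $p$. So $(\Lambda_i^+)$ satisfies the same inclusions as $(\Lambda_i)$, with the same indices.

Lift this modification to $M$, taking as its type the corresponding sum of fundamental coweights of $G$. That sum is $\sigma$-invariant. Hence the relative position of $y$ and $b\sigma y$ is unchanged both in $M_{\rm ad}$ and in $\pi_1(M)$. The new point lies in $X$, and Lemma 4.1 applies. After boundedly many steps, every lattice has the form $\{\operatorname{val}\ge j\}$. A bounded set contains only finitely many such points. This proves the first assertion.

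By (S4), (3.3) and properness, the points reached from a given point by chains of a given type form a closed set. Each irreducible component of $X$ is bounded, so it is covered by finitely many such sets and lies in one of them. Thus each equivalence class for Hecke chains is a union of connected components of $X$.

The preimages of the classes in $\mathcal M_C/K_p$ are therefore open. They are nonempty, by Lemma 4.1 with $y=y'$. Their period images form an open cover of $\mathcal F^a_C$. Images of distinct classes share no $C$-point, so they are disjoint. Since $\mathcal F^a_C$ is connected, there is one class.

For the bound on types, add finitely many chains joining the points of the finite set above. ∎

## 5. Lemmas on automorphisms and tori

For $j\in J$ with Jordan decomposition $j_sj_u$, put $j_n=j_sj_u^{p^{2n}}$. By Jacobson–Morozov in the centralizer of $j_s$, there is $\delta\in J$ with $\delta^nj\delta^{-n}=j_n$ for all $n\geq0$.

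**Lemma 5.1.** *Let $Y$ be the perfection of a finite type $k$-scheme, with a shtuka $P$ and a self-quasi-isogeny $\alpha$. Suppose that, for a fixed $y$, every pair $(P_y,j_n)$ occurs as a fibre of $(P,\alpha)$. Then $j$ is semisimple.*

*Proof.* Let $Q$ be the minimal polynomial of $\operatorname{Ad}j_s$. The loci where $Q(\operatorname{Ad}\alpha)\in p^e\operatorname{End}(\operatorname{ad}P)$ form a decreasing sequence of closed sets, so they stabilize. Since $Q(\operatorname{Ad}j_n)\to0$, we get $Q(\operatorname{Ad}j_n)=0$ for large $n$. Hence $j_u=1$. ∎

**Lemma 5.2** (compare [Ki, §2.2]). *For each maximal torus $T\subset J_b$, there are $m\in\mathcal M(C)$ and an embedding $e:T\to G_{\mathbb Q_p}$ with $jm=m\,e(j)$ for all $j\in T(\mathbb Q_p)$. The embedding $e$ is geometrically conjugate to the inclusion of $T$.*

*Proof.* After $\sigma$-conjugation, the centralizer of the maximal split subtorus of $T$ is a standard Levi subgroup $M$ containing $b$. The Newton point $\nu_b$ factors through that subtorus, so it is central in $M$. The Iwasawa argument in Proposition 4.2 shows that $b$ is $\sigma$-conjugate in $M$ into $M(W)\mu'(p)M(W)$, for a Weyl conjugate $\mu'$ of $\mu$.

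Choose a cocharacter $\mu_T$ of $T$ that is geometrically conjugate to $\mu'$ in $M$. Its Galois average is central in $M$ and has the same image as $\nu_b$ in $M^{\rm ab}$. So it equals $\nu_b$.

For the filtration defined by $\mu_T$, every $T$-stable subisocrystal therefore has equal Hodge and Newton numbers. The Harder–Narasimhan filtration is $T$-stable, so the filtration is weakly admissible. It gives a $T(\mathbb Q_p)$-fixed point of $\mathcal F^a$. Take $m$ above it. The map $e$ is conjugation by the crystalline comparison isomorphism at $m$. ∎

If $a\in\mathcal I_{\mathrm{sp}(m)}$ and $e(j)\in K_p$, then (3.1) gives
$$\langle a,m\rangle\cdot(e(j),g)=\langle j^{-1}ag,m\rangle.\tag{5.1}$$

Call $\gamma\in J\times G(\mathbb A_f^p)$ *rational* if all its components are geometrically conjugate to one element of $G(\mathbb Q)$ that fixes a point of $\mathcal D$. The components are then semisimple. On $\operatorname{Lie}G$ they have a common rational characteristic polynomial, with roots of absolute value one.

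If $\eta\in G(\mathbb A_f)$ fixes $[h,u]\in\mathrm{Sh}(C)$, then $u\eta u^{-1}$ lies in $G(\mathbb Q)$ and fixes $h$. Consequently, **if (5.1) holds and $ja=ag$, then $(j,g)$ is rational.**

**Lemma 5.3.** *Let $\Gamma\subset J\times G(\mathbb A_f^p)$ be a subgroup. Assume:*

- *The traces of $\operatorname{Ad}\gamma_v$ on $\operatorname{Lie}G$ are rational, independent of the finite place $v$, and bounded in $\mathbb R$.*
- *The components of $\Gamma$ lie in connected subgroups $Z_p\subset J_b$ and $Z_\ell\subset G_{\mathbb Q_\ell}$, all of the same dimension.*
- *For one $\ell$, the group $Z_\ell$ is reductive and $\Gamma$ is Zariski dense in it.*

*Then there is a reductive $\mathbb Q$-group $I$ with $I(\mathbb R)$ compact and $I_{\mathbb Q_v}\simeq Z_v$ for all $v$. These isomorphisms identify $I(\mathbb A_f)$ with the restricted product of the $Z_v(\mathbb Q_v)$, and $\Gamma$ with a Zariski dense subgroup of $I(\mathbb Q)$.*

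*Proof.* Let $A$ be the quotient of $\mathbb Q[\Gamma]$ by the radical of the trace form. Consider a semisimple representation with this character over a field $F$ of characteristic zero. The trace form on the span of $\Gamma$ is nondegenerate and takes rational values on $\Gamma$. So that span is $A\otimes F$.

Let $I$ be the Zariski closure of $\Gamma$ in $A^\times$. Then $I_{\mathbb Q_\ell}=Z_\ell$ at the given $\ell$. At any $v$, semisimplification maps the closure of $\Gamma$ in $Z_v$ onto $I$ with unipotent kernel. By dimension, the closure is $Z_v$ and the kernel is trivial. At $p$, this isomorphism is defined over $L$. It descends to $\mathbb Q_p$ because it matches dense sets of $\mathbb Q_p$-points.

Coordinates in a basis $\gamma_i\in\Gamma$ of $A$ are obtained from traces against the $\gamma_i$ by a fixed rational matrix. This gives the adelic identification. It also shows that $\Gamma$ is bounded in $A\otimes\mathbb R$. So $I(\mathbb R)$ contains a compact Zariski dense subgroup, and it is compact. ∎

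Suppose $I$ has the same absolute rank as $G$, and let $T\subset I$ be a maximal torus. Apply Lemma 5.2 to $T_{\mathbb Q_p}$, and define
$$\varepsilon:T(\mathbb A_f)\to G(\mathbb A_f),\qquad\varepsilon(t)=(e(t_p),t^p).$$

**Lemma 5.4.** *Suppose $[h,u]\in\mathrm{Sh}(C)$ is fixed by $\varepsilon(T_0)$, for a Zariski dense subgroup $T_0\subset T(\mathbb Q)$. Then $i=\operatorname{Int}(u)\circ\varepsilon$ comes from a $\mathbb Q$-embedding $T\to G$, and $h$ factors through $i(T)$. In particular, $[h,u]$ is special and is fixed by $\varepsilon(T(\mathbb Q))$.*

*Proof.* The group $i(T_0)$ lies in $G(\mathbb Q)$ and fixes $h$. At every place, the graph of $i$ is the Zariski closure of the same set of rational points. So $i$ is defined over $\mathbb Q$. The maximal torus $i(T)$ centralizes $h$, and hence contains its image. ∎

**Lemma 5.5** (Klyachko [Kl]). *Every adjoint $\mathbb Q$-group has a maximal torus satisfying weak approximation and the Hasse principle for torsors.*

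*Proof.* By restriction of scalars, consider an absolutely simple group over a number field. By Hilbert irreducibility, choose $T$ whose splitting group $\Delta$ contains the Weyl group $\Omega$. Then $\Delta=\Omega\rtimes\Theta$, where $\Theta$ is a group of diagram automorphisms. Its Sylow subgroups are cyclic.

Let $\hat T=X^*(T)\otimes\mathbb C^\times$. By Voskresenskii's exact sequence [Sa], it suffices to show that a class in $H^2(\Delta,X^*(T))=H^1(\Delta,\hat T)$ vanishing on all cyclic subgroups is zero.

Let $c$ represent such a class. For each simple root $\alpha$, we have $c(s_\alpha)\in\alpha\otimes\mathbb C^\times$. The simple coroots define a surjection $\hat T\to(\mathbb C^\times)^{\operatorname{rk}T}$. So we can subtract a coboundary to make $c$ trivial on $\Omega$. Then $c$ is a cocycle of $\Theta$ with values in $\hat T^\Omega$. This group is the kernel of that surjection, since the simple roots are a basis of $X^*(T)$.

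For $\theta\in\Theta$, the $\theta$-fixed subgroup of $(\mathbb C^\times)^{\operatorname{rk}T}$ is connected, so $\hat T^\theta$ maps onto it. Thus $H^1(\langle\theta\rangle,\hat T^\Omega)$ injects into $H^1(\langle\theta\rangle,\hat T)$. The class of $c$ therefore vanishes on every Sylow subgroup of $\Theta$, and so it is zero. ∎

## 6. Points with finite Hecke orbit

Say that $x\in S_\infty(k)$ has *finite Hecke orbit* if $xG(\mathbb A_f^p)$ has finite image in $S$. For $a\in\mathcal I_y$ and an open subgroup $U\subset J_y$, put
$$\Gamma_a(U)=\{(j,g)\in U\times G(\mathbb A_f^p):ja=ag\}.$$
This group projects isomorphically onto a finite index subgroup of the stabilizer of $x$. That stabilizer is discrete by (S1).

**Proposition 6.1.** *Let $a=(x,\iota)$ and $a'$ lie in $\mathcal I_y$. Suppose $x$ has finite Hecke orbit and $\Gamma_a(U)=\Gamma_{a'}(U)$ for some $U$. Then $a=a'$.*

*Proof.* Put $\Gamma=\Gamma_a(U)$. It is a cocompact lattice in $G(\mathbb A_f^p)$.

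**Step 1. Every $\gamma=(j,g)\in\Gamma$ has a rational power.**

Take $\delta$ as in §5 and a chain $c$ from $\delta y$ to $y$. Replace $\gamma$ by a power so that $j_s,j_u\in U_c$. Then every $j_n$ lies in $U_c$. By induction, $a_n=(\tau_c\delta)^na$ satisfies $j_na_n=a_ng$.

The underlying points of the $a_n$ lie on the fixed-point scheme of the Hecke correspondence of $g$ at level $K^p$. Over that scheme, $P$ has a tautological automorphism, with fibre $(P_y,j_n)$ at $a_n$. By Lemma 5.1, $j$ is semisimple.

Apply Lemma 5.2 to a maximal torus containing $j$, and transport $a$ along a chain $c'$ from $y$ to $\mathrm{sp}(m)$. After a further power, $j\in U_{c'}$ and $e(j)\in K_p$. Then (5.1) shows that $\gamma$ is rational.

**Step 2. The group $\Gamma$ is arithmetic.**

Choose $\ell\ne p$ at which $G$ splits. A subgroup of $\Gamma$ projects to a cocompact lattice in $G(\mathbb Q_\ell)$. This lattice is finitely generated, and it is Zariski dense by Borel density [Ma, II.4].

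Let $\rho:\Gamma\to G(\mathbb C)$ be the $\ell$-component under a fixed embedding $\mathbb Q_\ell\subset\mathbb C$. Let $\rho'$ be any component under any embedding of its coefficient field, which is $L$ at $p$. Take a finitely generated subgroup $\Gamma_1\subset\Gamma$ with $\rho(\Gamma_1)$ Zariski dense. Let $B$ be the Zariski closure of $(\rho,\rho')(\Gamma_1)$ in $G\times G$.

A finite index subgroup of $\Gamma_1$ is neat for $\operatorname{Ad}\rho\oplus\operatorname{Ad}\rho'$ [Ra, Theorem 6.11]. On this subgroup, Step 1 gives equality of the two characteristic polynomials without taking powers. So they agree on $B^\circ$, and both projections of $B^\circ$ have unipotent kernel.

The first projection is surjective. The kernel of the second embeds as a normal unipotent subgroup of $G$, so it is trivial. By dimension, $B^\circ$ is the graph of an automorphism of $G$. Since $G$ is adjoint, this graph is its own normalizer, and $B=B^\circ$.

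Vary $\Gamma_1$ and the embeddings. We find that adjoint traces on $\Gamma$ are rational and independent of $v$, and that every component of $\Gamma$ is dense in $G$. In particular, $\dim J_b=\dim G$. The traces are bounded by Step 1.

Lemma 5.3 now gives an adjoint group $I$, compact at infinity, with $I(\mathbb A_f)=J\times G(\mathbb A_f^p)$. The group $I(\mathbb Q)\cap U$ is discrete in $G(\mathbb A_f^p)$, so $\Gamma$ has finite index in it.

**Step 3. Comparison of two CM lifts.**

Choose $T\subset I$ as in Lemma 5.5, with its point $m$ and embedding $\varepsilon$. Transport $a$ and $a'$ along one chain and shrink $U$. We may then assume $y=\mathrm{sp}(m)$ and $e(T(\mathbb Q_p)\cap U)\subset K_p$.

By (5.1), the points
$$\langle a,m\rangle=[h,u],\qquad\langle a',m\rangle=[h',u']$$
are fixed by $\varepsilon(\Gamma\cap T(\mathbb Q))$. The subgroup $\Gamma\cap T(\mathbb Q)$ is Zariski dense in $T$. Lemma 5.4 gives two embeddings $i,i':T\to G$.

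By functoriality for zero-dimensional Shimura data, the Hodge–Tate period of $[h,u]$ is the flag defined by $e\,i^{-1}\mu_h$. The same holds for $[h',u']$. The two periods agree, and distinct Weyl conjugates define distinct flags. Hence $i^{-1}h=i'^{-1}h'$.

The transporter from $i$ to $i'$ is a $T$-torsor over $\mathbb Q$. It has the adelic point $u'u^{-1}$. It also has a real point. To see this, conjugate $h$ to $h'$ in $G(\mathbb R)$. Both embeddings then land in the compact connected centralizer of $h'$. They are conjugate in its complexification, and hence in the compact group.

By the Hasse principle, the torsor has a rational point. Therefore $[h',u']=[h,u]\varepsilon(t)$ for some $t\in T(\mathbb A_f)$. Since $\varepsilon(T(\mathbb Q))$ fixes $[h,u]$, weak approximation lets us take $t_p\in U$. By (5.1),
$$a'=t_p^{-1}at^p.$$

The equality of stabilizers now says that $t$ normalizes $\Gamma$. Since $\Gamma$ is Zariski dense in $I$, conjugation by $t$ is a $\mathbb Q$-automorphism of $I$. Since $I$ is adjoint, $t\in T(\mathbb Q)$. Thus $[h',u']=[h,u]$, and $a'=a$. ∎

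## 7. Independence of the chain

The next lemma follows the idea, due to Oort and Chai for Siegel varieties, of degenerating inside Hecke-stable subvarieties.

**Lemma 7.1.** *Every nonempty closed subset of $S$ that is stable under prime-to-$p$ Hecke correspondences contains a finite Hecke orbit.*

*Proof.* Work at the level of (S6), before perfection. Let $Y$ be a minimal nonempty closed Hecke-stable subset, with its reduced structure. By minimality, it lies in a single $G$-zip stratum. Each such stratum has finite Picard group [KW]. By (S5), a power of $\omega$ has a nowhere vanishing Hecke-invariant section $f$ on $Y$.

Let $Y^*$ be the normalization of the closure of $Y$ in the Baily–Borel compactification. We show that $f$ has order zero along every boundary divisor. An ample line bundle on the projective scheme $Y^*$ is then trivial, so $Y$ is finite.

Put $\ell=\ell_0$. Consider the real valuations $w$ on function fields of the $\ell$-power Hecke tower of $Y$ that lie over boundary divisors of $Y^*$. By (S6), $G(\mathbb Q_\ell)$ preserves this set of valuations and the number $w(f)$.

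The inertia group of any such $w$ in $K_\ell$ is $\exp(\mathbb Z_\ell N)$, for a nonzero nilpotent $N$. Indeed, $w$ is centred on the toroidal boundary. By Abhyankar's lemma, $N$ is a positive integral combination of the logarithms of the characteristic zero local monodromies there. These span a strictly convex cone (compare [BST, §2]).

Choose $g\in G(\mathbb Q_\ell)$ with $\operatorname{Ad}(g)N=\ell^2N$, and put $K_n=g^nK_\ell g^{-n}$. Applying the previous paragraph to a translate of $w$ shows that its inertia group in $K_n$ is unipotent and procyclic. That group is commensurable with $\exp(\mathbb Z_\ell N)$. It therefore lies in
$$\exp(\mathbb Q_\ell N)\cap K_n=\exp(\ell^{2n-c}\mathbb Z_\ell N)$$
for a constant $c$.

Let $e_n>0$ generate the value group of $w$ at level $K_n$. Tame ramification indices are indices of inertia groups. Comparing both levels with $K_n\cap K_\ell$ therefore gives $e_n\to0$.

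But $w(f)/e_n$ is the order of $f$ along one of the finitely many boundary divisors of $Y^*$. Hence $w(f)=0$. ∎

**Theorem 7.2.** *The map $\tau_c$ depends only on the endpoints of $c$.*

*Proof.* By Proposition 4.2, it suffices to show that closed chains act trivially. Fix a chain space $Z$, and let $Z'\subset Z$ be the closed locus where $\phi$ is an isomorphism. Call a point of $Z'_\infty$ *good* if $s=t$ and $\phi=1$ there. By (3.3), we must show that every $k$-point is good.

Apply Lemma 3.2 at each open normal subgroup of $K^p$. It shows that the good locus is the preimage of an intersection of open and closed subsets of the noetherian space $Z'$. So the complement of the good locus is the preimage of a closed subset. It is also stable under $G(\mathbb A_f^p)$.

By properness, the image of this complement in $S$ is closed and Hecke-stable. If it is nonempty, Lemma 7.1 gives, for some $b$, a closed chain $c$ and an element $a$ with finite Hecke orbit such that $\tau_c(a)\neq a$.

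By Lemma 3.4, $\Gamma_a(U_c)=\Gamma_{\tau_c(a)}(U_c)$. This contradicts Proposition 6.1. ∎

## 8. Proof of the main results

### Part (1)

Only finitely many classes $[b]$ occur, and each $X$ is the $J$-translate of a bounded subset [RZ]. By Proposition 4.2, each bounded part of $H$ is covered by the images of finitely many chain spaces. These map properly to $H$, so they give a $v$-cover of that part.

By Theorem 7.2, the maps $t$ and the isomorphisms $t^*P\simeq P'$ agree at all $k$-points of the overlaps. The overlaps are reduced, so they agree there. They descend by $v$-descent [BS, Theorem 4.1].

Theorem 7.2 also gives the groupoid laws and compatibility with Frobenius. Inversion exchanges $s$ and $t$, so both squares of [XZ, Hypothesis 7.3.2] are Cartesian.

### Parts (2), (3) and (4)

Use the transports to identify all the sets $\mathcal I_y$ with one set $\mathrm{Ig}$. It carries actions of $J$ and $G(\mathbb A_f^p)$. The Newton stratum of $b$ in $S_\infty(k)$ is
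$$J\backslash(\mathrm{Ig}\times X(k)),\qquad\text{with}\quad\mathrm{Fr}[a,y]=[a,(b\sigma)^ry].$$
The symbol $\langle a,m\rangle$ is now defined for all $a\in\mathrm{Ig}$ and $m\in\mathcal M(C)$. By (3.2), it is equivariant for $G(\mathbb Q_p)$. So (5.1) holds for all $j\in T(\mathbb Q_p)$.

Let $x=[a,y]$, and put
$$\Gamma=\Gamma_a=\{(j,g)\in J\times G(\mathbb A_f^p):ja=ag\}.$$
This group is discrete, since it meets $J_y\times K^p$ trivially. By Proposition 4.2, the isogeny class of $x$ consists of the points $[ag,y']$. It is therefore
$$\Gamma\backslash X(k)\times G(\mathbb A_f^p).\tag{8.1}$$
It remains to identify $\Gamma$.

*Every $(j,g)\in\Gamma$ is rational.* The points $x_n=[\delta^na,y]$ satisfy $x_ng=[\delta^na,j_n^{-1}y]$. The $j_n$ are bounded. So these isogenies lie in one bounded part of $H$, on the closed locus where $t=s\cdot g$ at level $K^p$. This locus carries a self-quasi-isogeny of $P$, and every $(P_y,j_n)$ occurs as a fibre. By Lemma 5.1, $j$ is semisimple. Lemma 5.2 and (5.1) then give rationality.

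*Frobenius lies in $\Gamma$.* For sufficiently divisible $n$, we have $\mathrm{Fr}^n x=x\pi^p$ with $\pi^p\in K^p$. There is a unique $\pi_p\in J$ with
$$\Phi^n(x,\iota)=\pi_p^{-1}(x,\iota)\pi^p.$$
Since $\Phi$ acts trivially on $\mathrm{Ig}$, the element $\pi=(\pi_p,\pi^p)$ lies in $\Gamma$. The components of $\pi^{-1}$ are the crystalline and geometric Frobenius elements. In particular, these are semisimple.

We have $\pi_p^{-1}y=(b\sigma)^{rn}y$. Choose $b$ decent and $n$ sufficiently divisible. Then $\pi_p^{-1}\in(rn\nu_b)(p)J_y$, and $(rn\nu_b)(p)$ is central in $J$. We may also assume that the eigenvalues of $\operatorname{Ad}\pi$ generate a torsion-free group.

Let $Z_v$ be the centralizer of $\pi_v$ in $J_b$ or $G_{\mathbb Q_v}$. It is connected and reductive, and it is unchanged when $\pi$ is replaced by a power. The valuations of the eigenvalues of $\pi_p$ recover $\nu_b$, so $Z_p$ is a form of the full centralizer of $\pi_p$ in $G$. Thus all the $Z_v$ have the same dimension and contain maximal tori. Let $Z$ be the restricted product of the $Z_v(\mathbb Q_v)$.

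For $\gamma\in\Gamma$, the conjugates $\pi^i\gamma\pi^{-i}$ lie in a compact set and in the discrete group $\Gamma$. So $\gamma$ commutes with a power of $\pi$. Hence $\Gamma\subset Z$.

*The quotient $\Gamma\backslash Z$ is compact.* This is Tate's finiteness argument, as in [Ki, §2.1]. For $z\in Z$,
$$\mathrm{Fr}^n[az^p,z_py]=[az^p,\pi_p^{-1}z_py]=[az^p,z_py]\,\pi^p.$$
So all these points lie in the finite set $S(\mathbb F_{p^{rn}})$ at level $K^p$. By (8.1), $Z$ is covered by finitely many double cosets $\Gamma z(J_y\times K^p)$.

Choose $\ell$ at which both $G$ and the characteristic polynomial of $\operatorname{Ad}\pi$ split. Then $Z_\ell$ is split. A subgroup of $\Gamma$ projects to a cocompact lattice in $Z_\ell(\mathbb Q_\ell)$, which is Zariski dense by Borel density. Lemma 5.3 gives a group $I_x$ with $I_x(\mathbb A_f)=Z$. Since $I_x(\mathbb R)$ is compact, $I_x(\mathbb Q)$ is discrete in $Z$. So $\Gamma$ has finite index in it.

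Let $T\subset I_x$ be a maximal torus, with associated $m$ and $\varepsilon$. By (5.1), $\langle a,m\rangle$ is fixed by $\varepsilon(\Gamma\cap T(\mathbb Q))$. By Lemma 5.4, it is special. Its reduction $[a,\mathrm{sp}(m)]$ is isogenous to $x$. This proves (4).

Lemma 5.4 also says that all of $\varepsilon(T(\mathbb Q))$ fixes $\langle a,m\rangle$. By (5.1) and injectivity in $a$, we get $T(\mathbb Q)\subset\Gamma$. Every element of $I_x(\mathbb Q)$ is semisimple and so lies in some maximal torus. Hence $\Gamma=I_x(\mathbb Q)$, which proves (2) and (3).

### Part (5)

Let $b$ be basic, so $\nu_b=0$. Then $\pi$ lies in a compact group and in $\Gamma$, so it has finite order. By our choice of $n$, it is trivial. Thus $I_x(\mathbb A_f)=J\times G(\mathbb A_f^p)$, and $x$ has finite Hecke orbit.

The rational embedding $i:T\to G$ of Lemma 5.4 is geometrically conjugate to the restriction of each local identification of $I_x$ with $G$. It therefore determines an inner twisting of $I_x$ with $G$ that is compatible with all of them.

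Let $x'=[a',y]$ be another basic point. The isomorphisms $I_x\to I_{x'}$ compatible with the inner twistings form an $I_x$-torsor. It has points at all finite places. It has a real point because both groups are compact. By the Hasse principle for adjoint groups [PlR, Theorem 6.22], it has a rational point.

It follows that $\Gamma_a$ and $\Gamma_{a'}$ are conjugate in $J\times G(\mathbb A_f^p)$. After translating $a'$, they are equal, and Proposition 6.1 gives $a=a'$. So there is one basic isogeny class.

By (1) and (2), the map in (5) is a bijective morphism. Its source is a finite union of quotients of $X$ by discrete cocompact subgroups of $J$ acting freely, so it is perfectly proper. The map is therefore a universal homeomorphism, and hence an isomorphism of perfect schemes [BS, Lemma 3.8]. ∎

### Proof of Corollary 1.2

The proof of [XZ, Theorem 1.1.4(1),(2)] in §§7.3–7.4 uses the Hodge type assumption through three inputs:

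- basic uniformization (Corollary 7.2.16);
- the Hecke diagram (Proposition 7.3.6);
- perfect smoothness of the maps to restricted shtukas (Proposition 7.2.4).

Theorem 1.1(5) and (1) supply the first two. The proof of the third uses only the local model diagram, which follows from the Kodaira–Spencer isomorphism in (S5). Their requirement that the centre be connected holds because $G$ is adjoint. ∎
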